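\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\Pur}{\mathrm{P}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\fw}[1]{\|#1\|_{\rightarrow}}
\newcommand{\bw}[1]{\|#1\|_{\leftarrow}}
\newcommand{\cmi}{\mathrm{I}(R:C|B)_\Phi}
\newcommand{\Ih}{\mathrm{I}^{\eps}_{\mathrm{h}}(R:C|B)_\Phi}

\begin{document}

\title{A tight one-shot characterization of quantum state redistribution}
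\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the one-shot communication cost of entanglement-assisted quantum
state redistribution, for every state and every error. Our bound is given by a
semidefinite program built from two Haagerup norms. It is a converse at error
$\eps$, and it is achievable at error $\eps+\delta$ with $2\log(1/\delta)+3$
additional qubits. This answers a question of Anshu, Jain and Warsi. We deduce
that $8\,\mathrm{I}(R:C|B)/\eps^2+O(\log(1/\eps)+1)$ qubits always suffice,
which answers a question of Anshu, Bab Hadiashar, Jain, Nayak and Touchette. We
also obtain a single-letter formula for the strong converse exponent of the task.
\end{abstract}

\section{Introduction}

In \textit{quantum state redistribution}, Alice (registers $AC$), Bob (register
$B$) and Reference (register $R$) share a pure state $\ket{\Phi}_{RABC}$. Alice
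has to hand $C$ over to Bob while keeping the joint state intact. Devetak and
Yard \cite{DY08,YD09} showed that, with free entanglement, the optimal asymptotic
rate is $\frac12\cmi$ qubits per copy. The task contains state merging
\cite{HOW07} and state splitting as the cases where $A$ or $B$ is trivial. Every
message of an interactive quantum protocol is an instance of it, so its one-shot
cost matters for quantum communication complexity \cite{Tou15}.

For merging and splitting, the one-shot cost is captured by the smooth
max-information \cite{BCR11,ADJ17}. For the general task, the first one-shot
protocols \cite{DHO16,BCT16} were based on decoupling. Anshu, Jain and Warsi
\cite{AJW18} improved on them with a bound that is the difference of a
max-relative entropy and a hypothesis testing relative entropy. The best bound
known to us is due to Anshu, Bab Hadiashar, Jain, Nayak and Touchette
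\cite{ABJNT23}, who replaced the product states in that difference by suitable
quantum Markov chains. No matching converse is known for any of these bounds. A
near-optimal expression does appear in \cite{ADJ17}, but it is an optimization
over unitaries on an ancilla of unbounded dimension. The conclusion of
\cite{AJW18} asks for an explicit quantity that captures the cost. The conclusion
of \cite{ABJNT23} repeats this question, and asks in addition whether the
one-shot cost can be bounded in terms of $\cmi$.

{\bf Our results:} We answer both questions. We define a quantity $\Ih$ by a
semidefinite program of size polynomial in $|A||B||C|$. Theorem~\ref{thm:main}
shows that $q^{\eps}(\Phi)$, the least number of qubits with which error $\eps$
can be achieved, satisfies
\[
q^{\eps+\delta}(\Phi)-2\log\frac1\delta-3\;\le\;\frac12\,\Ih\;\le\;q^{\eps}(\Phi)
\]
for all states, all $\eps\in[0,1)$ and all $\delta\in(0,1-\eps]$. The same program
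gives the optimal fidelity at any fixed communication up to a factor of $4$. This
is accurate enough to yield the exact strong converse exponent
(Theorem~\ref{thm:exponent}). The exponent is governed by an additive R\'enyi-type
quantity, which runs from the conditional mutual information to the fidelity of
recovery. In Theorem~\ref{thm:cmi} we show that
\[
q^{\eps}(\Phi)\;\le\;\frac{8\,\cmi}{\eps^2}+2\log\frac1\eps+9 ,
\]
and that the order $\cmi/\eps^2$ is optimal. A direct sum theorem for
bounded-round quantum communication follows (Corollary~\ref{cor:directsum}). A
bound of this order was stated earlier in \cite{Tou14}; we discuss its status in
Section~\ref{sec:compare}.

{\bf Techniques:} We describe a protocol by a single operator $W$ on $ABC$, its
amplitude between the initial and the final entangled state. The Haagerup norm of
$W$ is at most $1$ because the protocol is one-way. The transposed Haagerup norm
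of $W$ is at most the dimension of the message. We show that these two conditions
are essentially sufficient as well.

The proof adapts the operator space Grothendieck inequality \cite{PS02,HM08}, and
in particular its proof by Regev and Vidick \cite{RV14}, which uses embezzling
states \cite{vDH03}. Cooney, Junge, Palazuelos and P\'erez-Garc\'ia \cite{CJPP15}
applied that inequality to approximate the value of rank-one games without
communication up to a constant factor. They also identified the value under
unlimited one-way communication with a Haagerup norm. Our main observation is
that a bounded message rescales only one of the two norms. A few extra qubits
then make that constraint slack, and the constant-factor loss in the Grothendieck
inequality becomes an arbitrarily small error.

To reach the conditional mutual information, we take $W$ to be an average of
products of imaginary powers of the marginals of $\Phi$. Products of this kind
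are familiar from \cite{BSW15,JRSWW18,LKH23}. We choose the weights so that one
norm can be estimated on each boundary line of a strip.

\subsection*{Organisation of the paper}
Section~\ref{sec:prelims} contains definitions and the facts that we use.
Section~\ref{sec:main} proves the one-shot characterization and derives the strong
converse exponent. Section~\ref{sec:cmi} proves the bound in terms of the
conditional mutual information. Section~\ref{sec:compare} compares the results
with earlier work.

\section{Preliminaries}\label{sec:prelims}

All Hilbert spaces are finite dimensional, and $\log$ is to base $2$. A register
$X$ has Hilbert space $\cH_X$, dimension $|X|$ and set of states $\cD(X)$.
Marginals are indicated by subscripts. We write $\|\cdot\|$, $\|\cdot\|_1$ and
$\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms, and $\preceq$
for the positive semidefinite order. The fidelity is
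$\F(\rho,\sigma):=\|\sqrt\rho\sqrt\sigma\|_1$ and the purified distance is
$\Pur:=\sqrt{1-\F^2}$. With $S$ the von Neumann entropy, a pure state
$\Phi_{RABC}$ has conditional mutual information
\begin{equation}\label{eq:cmi}
\cmi=S(\Phi_{AC})-S(\Phi_A)+S(\Phi_{BC})-S(\Phi_B).
\end{equation}

The letters $a,a_i$ always denote linear maps $\cH_{AC}\to\cH_A$, and $b,b_i$
denote linear maps $\cH_B\to\cH_{BC}$. Thus $a\otimes b$ is an operator on $ABC$,
in which $C$ enters on Alice's side and leaves on Bob's side. Every operator $W$
on $ABC$ can be written as a finite sum $\sum_ia_i\otimes b_i$, which we call a
\textit{decomposition} of $W$. For example, $\id=\sum_c\bra{c}\otimes\ket{c}$ for
an orthonormal basis $\{\ket c\}$ of $\cH_C$.

\begin{definition}\label{def:main}
Let $W$ be an operator on $ABC$, let $\ket\Phi_{RABC}$ be a pure state, and let
$D>0$ and $\eps\in[0,1)$.
\begin{enumerate}
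\item {\bf Haagerup norm and its transpose.} With infima over all decompositions of $W$,
\[
\fw W:=\inf\Big\|\sum_ia_i^\dagger a_i\Big\|^{\frac12}\Big\|\sum_ib_ib_i^\dagger\Big\|^{\frac12},
\qquad
\bw W:=\inf\Big\|\sum_ia_ia_i^\dagger\Big\|^{\frac12}\Big\|\sum_ib_i^\dagger b_i\Big\|^{\frac12}.
\]
\item {\bf Relaxed fidelity.}
\[
\G_D(\Phi):=\max\big\{|\bra\Phi W\ket\Phi|:\ \fw W\le1,\ \bw W\le D\big\}.
\]
\item {\bf Smooth Haagerup conditional information.}
\[
\Ih:=2\log\min\big\{\bw W:\ \fw W\le1,\ |\bra\Phi W\ket\Phi|\ge\sqrt{1-\eps^2}\big\}.
\]
\end{enumerate}
\end{definition}

The following facts will be needed. The first two are standard in operator space
theory, and we include their short proofs.

\begin{fact}[Rotating a decomposition]\label{fact:rotate}
For a unitary matrix $(u_{ij})$, the families $a_i'=\sum_ju_{ij}a_j$ and
$b_i'=\sum_j\bar u_{ij}b_j$ decompose the same operator as $(a_i),(b_i)$. They also
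define the same maps $X\mapsto\sum_ia_iXa_i^\dagger$ and
$Y\mapsto\sum_ib_iYb_i^\dagger$. By such rotations and by deleting zero terms, any
decomposition can be turned into one in which both families are linearly
independent.
\end{fact}
\begin{proof}
The invariance follows from unitarity. If one family is linearly dependent, some
rotation makes one of its members zero. Delete that term and repeat.
\end{proof}

\begin{fact}\label{fact:norms}
Both $\fw\cdot$ and $\bw\cdot$ are norms, and their infima are attained. They
dominate the operator norm and are submultiplicative under tensor products. Each
is at most $|A||B||C|$ times the other. Moreover, $\fw\id=1$ and $\bw\id\le|C|$.
\end{fact}
\begin{proof}
The substitution $(a_i,b_i)\to(sa_i,b_i/s)$ lets us make the two factors in either
infimum equal. Concatenating two such balanced decompositions gives the triangle
inequality. Fact~\ref{fact:rotate} bounds the number of terms, so the infima are
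attained by compactness. For vectors $u,v$ we have
\[
\langle u,Wv\rangle=\sum_i\langle b_i^\dagger u,a_iv\rangle=\sum_i\langle a_i^\dagger u,b_iv\rangle,
\]
so the Cauchy--Schwarz inequality shows that both norms dominate $\|W\|$. Tensor
products of decompositions give submultiplicativity. The comparison between the
norms follows from $\Tr\sum_ia_i^\dagger a_i=\Tr\sum_ia_ia_i^\dagger$ and the same
identity for $b_i$. The last statement follows from
$\id=\sum_c\bra c\otimes\ket c$.
\end{proof}

\begin{fact}[See \cite{Tom16}]\label{fact:pur}
The purified distance is a metric on states. It does not increase under quantum
channels, and it dominates $\frac12\|\rho-\sigma\|_1$. For unit vectors,
$\Pur(u,v)=\sqrt{1-|\langle u,v\rangle|^2}\le\|u-v\|$.
\end{fact}

\begin{fact}[Haagerup and Thorbj\o rnsen \cite{HT99}; see also {\cite[Appendix A]{RV14}}]\label{fact:ht}
Let $x_1,\dots,x_m$ be matrices of a common shape. Let $G_1,\dots,G_m$ be
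independent $n\times n$ matrices whose entries are independent standard complex
Gaussians scaled to have variance $1/n$. Then
\[
\limsup_{n\to\infty}\E\Big\|\sum_jx_j\otimes G_j\Big\|^2\le
\bigg(\Big\|\sum_jx_j^\dagger x_j\Big\|^{\frac12}+\Big\|\sum_jx_jx_j^\dagger\Big\|^{\frac12}\bigg)^2 .
\]
\end{fact}

\begin{fact}[Lieb's concavity theorem \cite{Lie73}]\label{fact:lieb}
For $\theta\in[0,1]$ and any matrix $x$, the function
$\Tr(x^\dagger\sigma_1^\theta x\sigma_0^{1-\theta})$ is jointly concave in
$\sigma_0,\sigma_1\succeq0$.
\end{fact}

\begin{fact}[Minimax theorem \cite{Fan53}]\label{fact:fan}
Let $\mathcal F$ be a convex cone of continuous concave functions on a compact
convex set. If every $f\in\mathcal F$ has a nonnegative maximum, then there is a
point at which all $f\in\mathcal F$ are nonnegative.
\end{fact}

\begin{fact}[Poisson formula for a strip \cite{Wid61}]\label{fact:poisson}
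Let $h$ be bounded and continuous on $\{0\le\re z\le\frac12\}$, harmonic in the
interior, and nonnegative on both boundary lines. Then for $0<x<\frac12$,
\[
h(x)\ge\int_{\mathbb R}\frac{\sin2\pi x}{\cosh2\pi t-\cos2\pi x}\,h(\ii t)\,dt .
\]
\end{fact}

\section{Matching bounds on quantum state redistribution}\label{sec:main}

\textbf{Quantum state redistribution task}: Besides $\ket\Phi_{RABC}$, Alice and
Bob may share any state on further registers $E$ and $E'$. Alice applies a channel
$ACE\to AQ$ and sends $Q$, which consists of $q$ qubits. Bob applies a channel
$BE'Q\to BC$. If the resulting state is $\Phi'_{RABC}$, the protocol has fidelity
$\F(\Phi',\Phi)$ and error $\Pur(\Phi',\Phi)$. We write $\F^*(\Phi,q)$ for the
supremum of the fidelity over protocols with $q$ qubits.

\begin{theorem}[Converse and achievability]\label{thm:main}
Let $\ket\Phi_{RABC}$ be a pure state, $\eps\in[0,1)$ and $\delta\in(0,1-\eps]$.
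\begin{enumerate}
\item Every protocol with error at most $\eps$ communicates at least $\frac12\Ih$ qubits.
\item There is a protocol with error at most $\eps+\delta$ that communicates at most
\[
\frac12\,\Ih+2\log\frac1\delta+3
\]
qubits.
\item For every integer $q\ge0$ and every $D>0$,
\[
\frac{\G_D(\Phi)}{\big(1+\sqrt{D/2^q}\big)^2}\;\le\;\F^*(\Phi,q)\;\le\;\G_{2^q}(\Phi).
\]
\end{enumerate}
\end{theorem}

Replacing $W$ by $W^\dagger$ exchanges the roles of $A$ and $B$. Hence
$\Ih=\mathrm I^\eps_{\mathrm h}(R:C|A)_\Phi$, as for the conditional mutual
information.

To see that the bound is a semidefinite program, put
$\mathrm{vec}(x):=\sum_kx\ket k\otimes\ket k$, and let $\Tr_1$ and $\Tr_2$ trace out
the first and the second tensor factor. The matrix
$\hat W:=\sum_i\mathrm{vec}(a_i)\mathrm{vec}(b_i^\dagger)^\dagger$ is a
rearrangement of the entries of $W$. The positive semidefinite block matrices with
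upper right block $\hat W$ are exactly the sums $\sum_iv_iv_i^\dagger$, where
$v_i=\mathrm{vec}(a_i)\oplus\mathrm{vec}(b_i^\dagger)$ comes from a decomposition
of $W$. Up to transposition, the partial traces of the diagonal blocks are the four
sums in Definition~\ref{def:main}. Therefore $\frac12\Ih$ is the logarithm of the
least $D$ for which the following constraints are feasible:
\begin{gather*}
\begin{pmatrix}X&\hat W\\ \hat W^\dagger&Y\end{pmatrix}\succeq0,\qquad
\begin{pmatrix}X'&\hat W\\ \hat W^\dagger&Y'\end{pmatrix}\succeq0,\qquad
\re\Tr(\Phi_{ABC}W)\ge\sqrt{1-\eps^2},\\
\Tr_1X\preceq\id,\qquad\Tr_1Y\preceq\id,\qquad\Tr_2X'\preceq D\,\id,\qquad\Tr_2Y'\preceq D\,\id .
\end{gather*}
The two block matrices have order $(|A|^2+|B|^2)|C|$.

\medskip
\noindent\textit{Outline of the proof:} For the converse, the Schmidt coefficients
of the initial and final entangled states can be distributed between Alice and Bob
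in two ways, and each way bounds one norm. For achievability, the two norms of $W$
are in general attained by different decompositions. With the help of an embezzling
state, we pass to one decomposition $\sum_jx_j\otimes y_j$ that satisfies both
bounds. Alice stacks $d=2^q$ random linear combinations of the $x_j$, one for each
basis state of the message. Bob uses the conjugate combinations of the $y_j$. On
average they implement $W$. The bound $\fw W\le1$ says that their operators are
contractions on average, and the bound $\bw W\le D$ says that the fluctuations have
size $\sqrt{D/d}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $d:=2^q$. The proof has five parts.

\medskip
\noindent{\bf 1. The converse:} Consider any protocol. We purify the shared state,
give the purifying register to Alice, and dilate both channels to isometries
\[
U=\sum_{m=1}^dU_m\otimes\ket m_Q,\qquad V=\sum_{m=1}^dV_m\otimes\bra m_Q .
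\]
Then $\sum_mU_m^\dagger U_m=\id$ and $\sum_mV_mV_m^\dagger\preceq\id$, and every $U_m$
and $V_m$ is a contraction. Let $\ket\phi$ be the shared state. Since $\Phi$ is pure,
the fidelity equals $\bra\Phi\bra{\phi'}VU\ket\Phi\ket\phi$ for some unit vector
$\ket{\phi'}$ on the discarded registers. Take Schmidt decompositions
$\ket\phi=\sum_l\lambda_l\ket{ll}$ and $\ket{\phi'}=\sum_k\mu_k\ket{kk}$ between Alice
and Bob. Put $U_{mkl}:=\bra kU_m\ket l$ and $V_{mkl}:=\bra kV_m\ket l$. The fidelity
is then $\bra\Phi W\ket\Phi$, where
\[
W:=\sum_{m,k,l}\lambda_lU_{mkl}\otimes\mu_kV_{mkl}=\sum_{m,k,l}\mu_kU_{mkl}\otimes\lambda_lV_{mkl}.
\]
For the first decomposition,
\begin{align*}
\sum_{m,k,l}\lambda_l^2U_{mkl}^\dagger U_{mkl}&\preceq\sum_l\lambda_l^2\bra l\sum_mU_m^\dagger U_m\ket l=\id,\\
\sum_{m,k,l}\mu_k^2V_{mkl}V_{mkl}^\dagger&\preceq\sum_k\mu_k^2\bra k\sum_mV_mV_m^\dagger\ket k\preceq\id .
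\end{align*}
For the second,
\begin{align*}
\sum_{m,k,l}\mu_k^2U_{mkl}U_{mkl}^\dagger&\preceq\sum_k\mu_k^2\bra k\sum_mU_mU_m^\dagger\ket k\preceq d\,\id,\\
\sum_{m,k,l}\lambda_l^2V_{mkl}^\dagger V_{mkl}&\preceq\sum_l\lambda_l^2\bra l\sum_mV_m^\dagger V_m\ket l\preceq d\,\id .
\end{align*}
Thus $\fw W\le1$ and $\bw W\le d$. This proves item 1 and the upper bound in item 3.
The case $d=1$ of this computation is in \cite[Appendix A]{RV14}.

\medskip
\noindent{\bf 2. States and operators used by the protocols:} Fix $W$ with
$\fw W\le1$ and $\bw W\le D$. Let $|E|=|E'|=N$, and let
\[
\ket{\phi_N}_{EE'}:=\frac1{\sqrt{H_N}}\sum_{k=1}^N\frac1{\sqrt k}\ket{kk},\qquad H_N:=\sum_{k=1}^N\frac1k,
\]
be the embezzling state of \cite{vDH03}. Put $\ket\xi:=\ket\Phi\ket{\phi_N}$.
Claim~\ref{claim:embezzle} below provides finitely many maps
$x_j:\cH_{ACE}\to\cH_{AE}$ and $y_j:\cH_{BE'}\to\cH_{BCE'}$ such that
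\begin{equation}\label{eq:four}
K:=\sum_jx_j^\dagger x_j\preceq\id,\quad K':=\sum_jy_jy_j^\dagger\preceq\id,\quad
\sum_jx_jx_j^\dagger\preceq D\,\id,\quad\sum_jy_j^\dagger y_j\preceq D\,\id,
\end{equation}
and such that
\begin{equation}\label{eq:wN}
w_N:=\bra\xi\sum_jx_j\otimes y_j\ket\xi\longrightarrow\bra\Phi W\ket\Phi\qquad(N\to\infty).
\end{equation}

\medskip
\noindent{\bf 3. Construction of the protocol:} For item 2, let $W$ attain the
minimum in the definition of $\Ih$, and let $D:=\bw W$. Choose
$q:=\lfloor\log(4D/\delta^2)\rfloor+1$. By Fact~\ref{fact:norms},
$D\ge\sqrt{1-\eps^2}\ge\delta$, so $q$ is positive. This $q$ obeys the stated
bound, and $2\sqrt{D/d}<\delta$.

Let $z_{jm}$ be independent and uniform in $\{\pm1,\pm\ii\}$, and define
\begin{equation}\label{eq:UV}
U:=\frac1{\sqrt d}\sum_{j,m}z_{jm}\,x_j\otimes\ket m_Q,\qquad
V:=\frac1{\sqrt d}\sum_{j,m}\bar z_{jm}\,y_j\otimes\bra m_Q .
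\end{equation}
Put $T:=U^\dagger U+\id-K$ and $T':=VV^\dagger+\id-K'$. Take polar decompositions
\[
\begin{pmatrix}U\\ \sqrt{\id-K}\end{pmatrix}=\begin{pmatrix}\tilde U\\U_0\end{pmatrix}\sqrt T,
\qquad
\begin{pmatrix}V^\dagger\\ \sqrt{\id-K'}\end{pmatrix}=\begin{pmatrix}\tilde V^\dagger\\V_0^\dagger\end{pmatrix}\sqrt{T'},
\]
in which the columns on the right are isometries. In particular, $\tilde U$ and
$\tilde V$ are contractions. For a value of $z=(z_{jm})$ to be fixed below, the
protocol is as follows.
\begin{enumerate}
\item Alice and Bob share $\ket{\phi_N}_{EE'}$.
\item Alice applies a channel that has $\tilde U$ as one of its Kraus operators. She
sends $Q$ and discards $E$.
\item Bob applies a channel that has $\tilde V$ as one of its Kraus operators, and
discards $E'$.
\end{enumerate}
The other Kraus operators add a positive semidefinite term to the output. Hence
\begin{equation}\label{eq:contraction}
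\F(\Phi',\Phi)\ge|\bra\xi\tilde V\tilde U\ket\xi| .
\end{equation}
This holds for any two contractions and any shared pure state.

\medskip
\noindent{\bf 4. Analysis of the protocol:} We use a fourth moment estimate, as in
Haagerup's proof of the noncommutative Grothendieck inequality \cite{Haa85}. We have
\[
T-\id=\frac1d\sum_m\sum_{j\ne k}\bar z_{jm}z_{km}\,x_j^\dagger x_k .
\]
Since $\E z_{jm}=\E z_{jm}^2=0$, it follows that $\E T=\id$ and, by \eqref{eq:four},
\begin{equation}\label{eq:variance}
\E(\sqrt T-\id)^2\preceq\E(T-\id)^2=\frac1d\sum_{j\ne k}x_j^\dagger x_kx_k^\dagger x_j\preceq\frac Dd\,\id .
\end{equation}
The operator $V^\dagger$ has the same form as $U$, with $y_j^\dagger$ in place of
$x_j$. So the same statements hold for $T'$.

Consider the following vector-valued functions of $z$, with the inner product
$\E\langle\cdot,\cdot\rangle$:
\begin{align*}
u&:=U\ket\xi\oplus\sqrt{\id-K}\ket\xi\oplus0,&\tilde u&:=\tilde U\ket\xi\oplus U_0\ket\xi\oplus0,\\
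v&:=V^\dagger\ket\xi\oplus0\oplus\sqrt{\id-K'}\ket\xi,&\tilde v&:=\tilde V^\dagger\ket\xi\oplus0\oplus V_0^\dagger\ket\xi .
\end{align*}
All four are unit vectors. By \eqref{eq:variance},
$\|u-\tilde u\|^2=\E\bra\xi(\sqrt T-\id)^2\ket\xi\le D/d$, and likewise
$\|v-\tilde v\|^2\le D/d$. The inner product of $v$ and $u$ is
$\E\bra\xi VU\ket\xi=w_N$. The inner product of $\tilde v$ and $\tilde u$ is
$\E\bra\xi\tilde V\tilde U\ket\xi$. Fact~\ref{fact:pur} therefore gives
\[
\sqrt{1-\big|\E\bra\xi\tilde V\tilde U\ket\xi\big|^2}\le\sqrt{1-|w_N|^2}+2\sqrt{D/d}.
\]
By \eqref{eq:wN} and the choice of $q$, the right side is less than $\eps+\delta$ for
large $N$. Fix a value of $z$ for which $|\bra\xi\tilde V\tilde U\ket\xi|$ is at least
the modulus of the mean. Item 2 now follows from \eqref{eq:contraction}.

\medskip
\noindent{\bf 5. The lower bound in item 3:} Let $q$ and $D$ be arbitrary, and let
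$W$ attain $\G_D(\Phi)$. Alice and Bob share, in addition, a maximally entangled
state $\ket\Gamma$ of rank $n$. In \eqref{eq:UV}, replace $z_{jm}$ by a Gaussian
matrix $G_{jm}$ as in Fact~\ref{fact:ht}, acting on Alice's half of $\Gamma$. Replace
$\bar z_{jm}$ by the entrywise conjugate $\bar G_{jm}$, acting on Bob's half. Since
$\bra\Gamma G\otimes\bar G'\ket\Gamma=\frac1n\Tr(GG'^\dagger)$, we have
$\E\bra\xi\bra\Gamma VU\ket\xi\ket\Gamma=w_N$. Applying \eqref{eq:contraction} to
$U/\|U\|$ and $V/\|V\|$ gives
\[
|w_N|\le\F^*(\Phi,q)\;\E\big(\|U\|\,\|V\|\big)\le\F^*(\Phi,q)\,\sqrt{\E\|U\|^2\;\E\|V\|^2}.
\]
The coefficients $x_{jm}:=x_j\otimes\ket m/\sqrt d$ of $U$ satisfy
$\sum x_{jm}^\dagger x_{jm}\preceq\id$ and $\sum x_{jm}x_{jm}^\dagger\preceq(D/d)\,\id$.
So $\limsup_n\E\|U\|^2\le(1+\sqrt{D/d})^2$ by Fact~\ref{fact:ht}, and the same holds
for $V$. Let $n\to\infty$ and then $N\to\infty$.
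\end{proof}

\subsection{Claims used in the proof of Theorem~\ref{thm:main}}

The first claim is an argument of Oikhberg and Pisier \cite{OP99}. The second is the
line matrix construction of Regev and Vidick \cite{RV14}. We prove both in the form
that we need.

\begin{claim}\label{claim:common}
If $\fw W\le1$ and $\bw W\le D$, then there are a decomposition
$W=\sum_ia_i\otimes b_i$ and numbers $t_i>0$ such that
\[
\sum_ia_i^\dagger a_i\preceq\id,\quad\sum_ib_ib_i^\dagger\preceq\id,\quad
\sum_it_ia_ia_i^\dagger\preceq D\,\id,\quad\sum_it_i^{-1}b_i^\dagger b_i\preceq D\,\id .
\]
\end{claim}
\begin{proof}
Take balanced decompositions $(a_i),(b_i)$ and $(a_i'),(b_i')$ that attain $\fw W$ and
$\bw W$. By Fact~\ref{fact:rotate}, we may assume that all four families are linearly
independent. Both decompositions are then rank factorizations of the tensor $W$. So
they have the same length, and $a_i'=\sum_jL_{ij}a_j$ and
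$b_i'=\sum_j(L^{-1})_{ji}b_j$ for an invertible matrix $L$. Rotate the two
decompositions by the two unitaries in a singular value decomposition of $L$. This
makes $L$ diagonal, with positive entries $\sqrt{t_i}$. Then $a_i'=\sqrt{t_i}\,a_i$ and
$b_i'=b_i/\sqrt{t_i}$, which gives the four inequalities.
\end{proof}

\begin{claim}\label{claim:embezzle}
If $\fw W\le1$ and $\bw W\le D$, then for every $N$ there are maps $x_j,y_j$ satisfying
\eqref{eq:four}, and they can be chosen so that \eqref{eq:wN} holds.
\end{claim}
\begin{proof}
Take $a_i,b_i,t_i$ from Claim~\ref{claim:common}. For $1\le k,l\le N$, let $L^i_{kl}$ be
the length of the interval $(t_i(k-1),t_ik]\cap(l-1,l]$. Then $\sum_kL^i_{kl}\le1$ and
$\sum_lL^i_{kl}\le t_i$. For $j=(i,k,l)$, define
\[
x_j:=\sqrt{L^i_{kl}}\;a_i\otimes\ket k\bra l_E,\qquad
y_j:=\sqrt{L^i_{kl}/t_i}\;b_i\otimes\ket k\bra l_{E'} .
\]
The four sums in \eqref{eq:four} are at most the four sums in
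Claim~\ref{claim:common}, tensored with the identity. Moreover,
$\bra{\phi_N}\sum_jx_j\otimes y_j\ket{\phi_N}=\sum_ic_N(t_i)\,a_i\otimes b_i$, where
\[
c_N(t_i)=\frac1{H_N}\sum_{k,l}\frac{L^i_{kl}}{\sqrt{t_ikl}}
=\frac1{H_N}\int_0^{N\min(1,t_i)}\frac{ds}{\sqrt{t_i\lceil s/t_i\rceil\lceil s\rceil}} .
\]
For fixed $t_i$, the integrand is bounded and equals $1/s+O(1/s^2)$ as $s\to\infty$.
Since $H_N=\ln N+O(1)$, we get $c_N(t_i)\to1$.
\end{proof}

\subsection{Asymptotic and i.i.d.\ analysis}

Below the rate $\frac12\cmi$, the fidelity decays exponentially \cite{LWD16}. We now
find the exact exponent. For $\theta\in[0,1]$ and a pair
$\sigma=(\sigma_0,\sigma_1)\in\cD(AC)\times\cD(A)$, put
\[
p_\sigma(a):=\Tr\big(a^\dagger\sigma_1^{\theta}a\,\sigma_0^{1-\theta}\big),
\]
where a zeroth power is the identity. For $\tau\in\cD(BC)\times\cD(B)$, the same formula
defines $p_\tau(b^\dagger)$. For an operator $M$ on $ABC$, let
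\begin{equation}\label{eq:Ntheta}
\N_\theta(M):=\inf_{\sigma,\tau}\;\max_{a,b\ne0}\;
\frac{|\Tr\,M(a\otimes b)|}{\sqrt{p_\sigma(a)\,p_\tau(b^\dagger)}},
\end{equation}
with the infimum over full-rank states. The inner maximum is the largest singular value
of a weighted rearrangement of $M$. We write $\N_\theta(\Phi):=\N_\theta(\Phi_{ABC})$
and, for $\theta>0$, $\J_\theta(\Phi):=-\frac2\theta\log\N_\theta(\Phi)$.

\begin{theorem}[Strong converse exponent]\label{thm:exponent}
For every pure state $\Phi_{RABC}$ and every $r\ge0$,
\[
\lim_{n\to\infty}-\frac1n\log\F^*\big(\Phi^{\otimes n},\lfloor nr\rfloor\big)
=\max_{\theta\in[0,1]}\big(-\log\N_\theta(\Phi)-\theta r\big).
\]
The quantity $\J_\theta$ is additive under tensor products. It satisfies
$\J_\theta(\Phi)\le\cmi$ and $\lim_{\theta\to0}\J_\theta(\Phi)=\cmi$.
\end{theorem}

The proof uses the following claim, which is proved afterwards. For a finite family,
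put $m_\theta(a_i):=\max_\sigma\sum_ip_\sigma(a_i)$, and define $m_\theta(b_i^\dagger)$
in the same way.

\begin{claim}\label{claim:N}
Let $\theta\in[0,1]$.
\begin{enumerate}
\item[(a)] $\N_\theta(M)$ is the maximum of $|\sum_i\Tr\,M(a_i\otimes b_i)|$ over families
with $m_\theta(a_i)\le1$ and $m_\theta(b_i^\dagger)\le1$. In particular, $\N_\theta$ is a
norm, and $\N_0$ and $\N_1$ are the dual norms of $\fw\cdot$ and $\bw\cdot$.
\item[(b)] $\N_\theta(M\otimes M')=\N_\theta(M)\,\N_\theta(M')$.
\item[(c)] $\N_\theta(M)\le\N_0(M)^{1-\theta}\,\N_1(M)^\theta$.
\item[(d)] If $k\ge1$ is an integer with $2^k\ge|A||B||C|$, then
\[
\sup_{D>0}D^{-\theta}\G_D(\Phi)\le\N_\theta(\Phi)\le6k\,\sup_{D>0}D^{-\theta}\G_D(\Phi).
\]
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Additivity is Claim~\ref{claim:N}(b).

\medskip
\noindent{\bf 1. The exponent:} By Fact~\ref{fact:norms} and rescaling of $W$, we have
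$\min(1,D/|C|)\le\G_D\le1$ and, for all $D,D'>0$ and $s\ge1$,
\begin{equation}\label{eq:Gprops}
\G_{DD'}(\Phi\otimes\Psi)\ge\G_D(\Phi)\,\G_{D'}(\Psi),\qquad\G_D\le\G_{sD}\le s\,\G_D .
\end{equation}
By Fekete's lemma, for every real $r$,
\[
f(r):=\lim_n\frac1n\log\G_{2^{nr}}(\Phi^{\otimes n})=\sup_n\frac1n\log\G_{2^{nr}}(\Phi^{\otimes n})
\]
exists and is finite. By \eqref{eq:Gprops}, $f$ is midpoint concave, nondecreasing and
$1$-Lipschitz. So it is concave, with slopes in $[0,1]$. Item 3 of
Theorem~\ref{thm:main} shows that $\F^*(\Phi^{\otimes n},\lfloor nr\rfloor)$ is within a
factor of $8$ of $\G_{2^{nr}}(\Phi^{\otimes n})$. Hence the limit in the theorem is
$-f(r)$.

Apply Claim~\ref{claim:N}(b) and (d) to $\Phi^{\otimes n}$, with $nk$ in place of $k$,
and let $n\to\infty$. This gives
\[
\log\N_\theta(\Phi)=\sup_{s\in\mathbb R}\big(f(s)-\theta s\big).
\]
Thus $f(r)\le\log\N_\theta(\Phi)+\theta r$ for all $\theta$, with equality when $\theta$
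is a supergradient of $f$ at $r$. This is the stated formula.

\medskip
\noindent{\bf 2. The limit $\theta\to0$:} For $r>\frac12\cmi$, the fidelity tends to $1$
\cite{DY08,YD09}. The formula then implies $\J_\theta(\Phi)\le\cmi$, and in particular
$\liminf_{\theta\to0}\N_\theta(\Phi)\ge1$.

For the other direction, take families $(a_i^\theta),(b_i^\theta)$ that attain the maximum
in Claim~\ref{claim:N}(a), with phases chosen to make the sum nonnegative. Their length is
bounded by Fact~\ref{fact:rotate}. Their norms are bounded, as one sees by taking
$\sigma,\tau$ maximally mixed. It therefore suffices to consider a sequence $\theta\to0$
along which they converge, say to $(a_i),(b_i)$. The limits satisfy
\[
\sum_ia_i^\dagger a_i\preceq\id,\qquad\sum_ib_ib_i^\dagger\preceq\id,\qquad
\sum_i\langle b_i^\dagger\Phi,a_i\Phi\rangle\ge1 .
\]
So the Cauchy--Schwarz inequality is tight. This means that
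$a_i\ket\Phi=b_i^\dagger\ket\Phi$ for all $i$, and that $\sum_ia_i^\dagger a_i$ and
$\sum_ib_ib_i^\dagger$ both fix $\ket\Phi$. Consequently,
\[
\sum_ia_i\Phi_{AC}a_i^\dagger=\Tr_{RB}\sum_ib_i^\dagger\Phi\,b_i=\Phi_A .
\]
Put $\alpha_\theta:=\sum_i\|a_i^\theta\ket\Phi\|^2$ and
$\beta_\theta:=\sum_i\|(b_i^\theta)^\dagger\ket\Phi\|^2$. Take
$\sigma=(\Phi_{AC},\sigma_1)$ with $\sigma_1$ of full rank, and expand the powers to first
order in $\theta$:
\[
1\ge\sum_ip_\sigma(a_i^\theta)=\alpha_\theta+\theta\big(\Tr\,\Phi_A\ln\sigma_1-\Tr\,\Phi_{AC}\ln\Phi_{AC}\big)+o(\theta).
\]
Letting $\sigma_1$ approach $\Phi_A$ gives
$\liminf(1-\alpha_\theta)/\theta\ge(S(\Phi_{AC})-S(\Phi_A))\ln2$. Symmetrically,
$\liminf(1-\beta_\theta)/\theta\ge(S(\Phi_{BC})-S(\Phi_B))\ln2$. Finally,
$-\ln\N_\theta(\Phi)\ge1-\N_\theta(\Phi)\ge1-\frac12(\alpha_\theta+\beta_\theta)$.
Together with \eqref{eq:cmi}, this gives $\liminf\J_\theta(\Phi)\ge\cmi$.
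\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:N}]
(a) Let $\nu$ be the maximum in the statement. It is attained, by
Fact~\ref{fact:rotate} and compactness. The Cauchy--Schwarz inequality gives
$\nu\le\N_\theta(M)$. Conversely, associate with each pair of families the function
\[
(\sigma,\tau)\mapsto\sum_i\big(\nu\,p_\sigma(a_i)+\nu\,p_\tau(b_i^\dagger)-2\,\re\Tr\,M(a_i\otimes b_i)\big).
\]
These functions form a convex cone. They are concave by Fact~\ref{fact:lieb}, and each has
a nonnegative maximum by the definition of $\nu$. By Fact~\ref{fact:fan}, they are all
nonnegative at one point $(\sigma,\tau)$. Apply this to a single term $(sa,b/s)$, and
optimize over $s$ and the phase of $a$. We obtain
$|\Tr\,M(a\otimes b)|\le\nu\sqrt{p_\sigma(a)p_\tau(b^\dagger)}$. Mixing each state with
weight $\eta$ of the maximally mixed state makes it full rank, and costs at most a factor
$(1-\eta)^{-1}$. Hence $\N_\theta(M)\le\nu$. The statements about $\theta=0,1$ follow from
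$m_0(a_i)=\|\sum_ia_i^\dagger a_i\|$ and $m_1(a_i)=\|\sum_ia_ia_i^\dagger\|$.

(b) Product states in \eqref{eq:Ntheta} give ``$\le$'', since the largest singular value is
multiplicative. By (a), ``$\ge$'' follows once we know that $m_\theta$ is multiplicative on
families $(a_i\otimes a_j')_{i,j}$. This is the multiplicativity of the $p\to p$ norm of
completely positive maps \cite{DJKR06}, with $p=1/\theta$. Here is a direct argument. The
cases $\theta=0,1$ are clear, so let $0<\theta<1$. By continuity, we may assume that each
family spans the space of all maps. At a maximizer, with value $m$, the equality case of
H\"older's inequality gives
\[
\sum_ia_i^\dagger\sigma_1^\theta a_i=m\,\sigma_0^\theta,\qquad
\sum_ia_i\sigma_0^{1-\theta}a_i^\dagger=m\,\sigma_1^{1-\theta}.
\]
By the spanning assumption, both states have full rank. These equations are preserved by
tensor products. Hence the product of two maximizers is a full-rank pair that is optimal in
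each argument separately. It is thus a stationary point of a smooth concave function
(Fact~\ref{fact:lieb}), and so a global maximizer.

(c) Choose $\sigma_0,\tau_0$ nearly optimal for $\N_0(M)$ and $\sigma_1,\tau_1$ nearly
optimal for $\N_1(M)$. For $\|a\|_2=\|b\|_2=1$, apply Hadamard's three-lines theorem on
$0\le\re z\le1$ to
\[
z\mapsto\Tr\,M\big(\sigma_1^{-z/2}a\,\sigma_0^{-(1-z)/2}\otimes\tau_0^{-(1-z)/2}b\,\tau_1^{-z/2}\big).
\]
Its modulus on the two boundary lines is bounded by the inner maxima in
\eqref{eq:Ntheta} for $\theta=0$ and $\theta=1$. Its largest modulus at $z=\theta$, over
all such $a,b$, is the inner maximum for $\theta$.

(d) Let $W$ attain $\G_D(\Phi)$, and take $a_i,b_i,t_i$ from Claim~\ref{claim:common}.
H\"older's inequality in the eigenbases of $\sigma_0$ and $\sigma_1$ gives
\[
\sum_ip_\sigma(t_i^{\theta/2}a_i)\le\Big(\sum_i\Tr\,a_i^\dagger a_i\sigma_0\Big)^{1-\theta}
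\Big(\sum_it_i\Tr\,a_ia_i^\dagger\sigma_1\Big)^{\theta}\le D^\theta .
\]
The same bound holds for the family $t_i^{-\theta/2}b_i^\dagger$. So
$\G_D(\Phi)\le D^\theta\N_\theta(\Phi)$ by (a).

For the second inequality we use a dyadic decomposition from real interpolation
\cite{BL76}. The dual of the maximum of two norms is the infimal convolution of their
duals, so
\[
\G_D(\Phi)=\min_M\big(\N_0(M)+D\,\N_1(\Phi_{ABC}-M)\big).
\]
For $-k\le j\le k$, let $M_j$ be a minimizer for $D=2^j$. By Fact~\ref{fact:norms}, one of
the two constraints defining $\G_D$ is redundant at $j=\pm k$. We may therefore take
$M_{-k}=0$ and $M_k=\Phi_{ABC}$. By \eqref{eq:Gprops}, the differences
$\Delta_j:=M_{j+1}-M_j$ satisfy
\[
\N_0(\Delta_j)\le\G_{2^j}+\G_{2^{j+1}}\le3\,\G_{2^j},\qquad
\N_1(\Delta_j)\le2^{-j}\G_{2^j}+2^{-j-1}\G_{2^{j+1}}\le2\cdot2^{-j}\G_{2^j}.
\]
By (c), $\N_\theta(\Delta_j)\le3\cdot2^{-j\theta}\G_{2^j}$. The $2k$ differences sum to
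$\Phi_{ABC}$, and the triangle inequality completes the proof.
\end{proof}

The endpoint $\theta=1$ is a familiar quantity. There, the $b_i$ in Claim~\ref{claim:N}(a)
are Kraus operators of a trace non-increasing map $B\to BC$, and the $a_i$ form a
contraction on the purifying registers. By Uhlmann's theorem, $\N_1(\Phi)$ is the maximum
of $\F(\Phi_{RBC},\mathcal R(\Phi_{RB}))$ over channels $\mathcal R:B\to BC$, which is the
(root) fidelity of recovery \cite{SW15}. So at $\theta=1$, additivity is the theorem of
Berta and Tomamichel \cite{BT16}, and $\J_1(\Phi)\le\cmi$ is the inequality of Fawzi and
Renner \cite{FR15}.

\section{Connecting the one-shot cost with conditional mutual information}\label{sec:cmi}

\begin{theorem}\label{thm:cmi}
Let $\eps\in(0,1)$ and $\gamma:=1-\sqrt{1-\eps^2}$, so that $\gamma\ge\eps^2/2$. Every pure
state $\Phi_{RABC}$ satisfies
\begin{equation}\label{eq:substate}
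\frac12\,\Ih\le\frac{\cmi}{\gamma}+4 .
\end{equation}
Consequently, for $\delta\in(0,1-\eps]$,
\begin{equation}\label{eq:cost}
q^{\eps+\delta}(\Phi)\le\frac{\cmi}{\gamma}+2\log\frac1\delta+7
\qquad\text{and}\qquad
q^\eps(\Phi)\le\frac{8\,\cmi}{\eps^2}+2\log\frac1\eps+9 .
\end{equation}
Conversely, for every $c<\frac1{2\gamma}$ there are states with $\cmi$ arbitrarily large and
$q^\eps(\Phi)\ge\frac12\Ih\ge c\,\cmi$.
\end{theorem}

\begin{proof}
In this proof, all powers of a state, including the zeroth, are taken on its support.

\medskip
\noindent{\bf 1. An analytic family of operators:} For $z\in\mathbb C$, define
\[
a_c(z):=\Phi_A^{-z}\bra c\,\Phi_{AC}^z,\qquad b_c(z):=\Phi_{BC}^z\ket c\,\Phi_B^{-z},\qquad
W(z):=\sum_ca_c(z)\otimes b_c(z).
\]
Thus $W(z)=(\Phi_A^{-z}\otimes\Phi_{BC}^z)(\Phi_{AC}^z\otimes\Phi_B^{-z})$. This function is
entire, and it is bounded on vertical strips. If $\re z=0$, all the powers are contractions,
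so $\sum_ca_c^\dagger a_c\preceq\id$ and $\sum_cb_cb_c^\dagger\preceq\id$. If
$\re z=\frac12$, then
\[
\sum_ca_ca_c^\dagger=\Phi_A^{-z}\,(\Tr_C\Phi_{AC})\,\Phi_A^{-\bar z}\preceq\id,\qquad
\sum_cb_c^\dagger b_c=\Phi_B^{-\bar z}\,(\Tr_C\Phi_{BC})\,\Phi_B^{-z}\preceq\id .
\]
Therefore, for all real $t$,
\begin{equation}\label{eq:boundary}
\fw{W(\ii t)}\le1,\qquad\bw{W(\tfrac12+\ii t)}\le1 .
\end{equation}

\medskip
\noindent{\bf 2. A boundary estimate:} Let $h(z):=1-\re\bra\Phi W(z)\ket\Phi$ and
$\kappa:=\cmi\ln2$. By \eqref{eq:boundary} and Fact~\ref{fact:norms}, $h$ is nonnegative on
both boundary lines of the strip $0\le\re z\le\frac12$. The support projector of every
marginal fixes $\ket\Phi$. Hence $h(0)=0$, and the product rule together with
\eqref{eq:cmi} gives $h(x)/x\to\kappa$ as $x\downarrow0$. Divide the inequality of
Fact~\ref{fact:poisson} by $x$ and apply Fatou's lemma. This gives the following form of
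Julia's lemma:
\begin{equation}\label{eq:julia}
\int_{\mathbb R}\frac{\pi\,h(\ii t)}{\sinh^2\pi t}\,dt\le\kappa .
\end{equation}

\medskip
\noindent{\bf 3. Averaging:} Put $\lambda:=\kappa/\gamma+3$, and define
\[
k(t):=\frac1Z\,\frac{\pi\sin^2\lambda t}{\sinh^2\pi t},\qquad W:=\int_{\mathbb R}k(t)\,W(\ii t)\,dt,
\]
where $Z$ makes $k$ a probability density. We have
$\int_{\mathbb R}\frac{\sin^2\lambda t}{\pi t^2}dt=\lambda$. The function
$\frac1{\pi t^2}-\frac\pi{\sinh^2\pi t}$ is nonnegative and is the derivative of
$\coth\pi t-\frac1{\pi t}$, so its integral is $2$. Hence
$Z\ge\lambda-2=\kappa/\gamma+1$.

By \eqref{eq:boundary}, $\fw W\le1$. By \eqref{eq:julia} and $\sin^2\lambda t\le1$,
\[
1-\re\bra\Phi W\ket\Phi=\int_{\mathbb R}k(t)\,h(\ii t)\,dt\le\frac\kappa Z\le\gamma .
\]
So $W$ is feasible in the definition of $\Ih$. The function $k$ is analytic for
$|\mathrm{Im}\,t|<1$ and decays exponentially there. We may thus shift the contour:
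\[
W=\int_{\mathbb R}k(t-\tfrac\ii2)\,W(\tfrac12+\ii t)\,dt .
\]
Now $|\sin\lambda(t-\frac\ii2)|\le\cosh\frac\lambda2$ and
$|\sinh\pi(t-\frac\ii2)|=\cosh\pi t$. By \eqref{eq:boundary} and $Z\ge1$,
\[
\bw W\le\frac{\cosh^2(\lambda/2)}Z\int_{\mathbb R}\frac{\pi\,dt}{\cosh^2\pi t}
=\frac{1+\cosh\lambda}Z\le0.56\,e^\lambda ,
\]
where the last step uses $\lambda\ge3$. Since $0.56\,e^3<16$, this proves
\eqref{eq:substate}. Theorem~\ref{thm:main} gives the first bound in \eqref{eq:cost}. The
second follows from the first on replacing both $\eps$ and $\delta$ by $\eps/2$.

\medskip
\noindent{\bf 4. The lower bound:} Choose $p\in(\gamma,1)$ with $c<\frac1{2p}$. Let $A$ and
$B$ be trivial, and let
\[
\ket\Phi_{RC}:=\sqrt{1-p}\,\ket{00}+\sqrt{p/n}\,\sum_{j=1}^n\ket{jj}.
\]
Then $\cmi=2S(\Phi_C)=2p\log n+O(1)$. The $a_i$ are now row vectors and the $b_i$ are column
vectors, so $\|W\|_1\le\bw W$ by the Cauchy--Schwarz inequality. Any feasible $W$ therefore
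satisfies
\[
1-\gamma\le|\Tr\,\Phi_CW|\le(1-p)\|W\|+\frac pn\|W\|_1\le1-p+\frac pn\bw W .
\]
Hence $\frac12\Ih\ge\log n+\log\frac{p-\gamma}p$, which exceeds $c\,\cmi$ for large $n$.
\end{proof}

We turn to interactive protocols with shared entanglement. Assume that the local operations
are isometries and that the input is purified by $R$. Let $C_j$ be the $j$-th message, and
let $B_j$ be all the registers that its receiver holds when it is sent. Touchette's
\textit{quantum information cost} is $\mathrm{QIC}:=\frac12\sum_j\mathrm I(R:C_j|B_j)$. For a
relation $f$ and an input distribution $\mu$, let $\mathrm Q^\ell_\mu(f,\eta)$ be the least
number of qubits sent by an $\ell$-message protocol with error probability at most $\eta$.

\begin{cor}\label{cor:directsum}
Let $\eps\in(0,1)$ and $s:=\ell\,(2\log\frac\ell\eps+9)$. The final state of an
$\ell$-message protocol can be reproduced within purified distance $\eps$ by an
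$\ell$-message protocol that sends at most $16\,\ell^2\,\mathrm{QIC}/\eps^2+s$ qubits.
Consequently, suppose that an $\ell$-message protocol with $q$ qubits solves $n$ independent
instances of $(f,\mu)$, each with error probability at most $\eta$. Then
\[
q\ge\frac{n\,\eps^2}{16\,\ell^2}\,\big(\mathrm Q^\ell_\mu(f,\eta+\eps)-s\big).
\]
\end{cor}
\begin{proof}
Replace each message by the protocol from \eqref{eq:cost} with error $\eps/\ell$, applied to
the state that the original protocol has at that point. By Fact~\ref{fact:pur}, the errors
add up to at most $\eps$. This proves the first statement. The information cost is at most
the communication, and the $\ell$-message information complexity is additive \cite{Tou15}.
These two facts turn the protocol for $n$ instances into $\ell$-message protocols for one
instance, with error at most $\eta$ and with $\mathrm{QIC}$ at most $q/n$ up to an
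arbitrarily small excess. Now apply the first statement.
\end{proof}

\section{Comparison with previous work}\label{sec:compare}

\subsection{One-shot communication cost}

Up to smoothing and an additive $O(\log\frac1\eps)$, the bounds of \cite{AJW18} and
\cite{ABJNT23} both have the form
\[
\frac12\min_\sigma\big(\mathrm D_{\max}(\Phi_{RBC}\|\sigma_{RBC})-\mathrm D_{\mathrm H}(\Phi_{BC}\|\sigma_{BC})\big),
\]
where $\mathrm D_{\max}$ and $\mathrm D_{\mathrm H}$ are the max-relative entropy and the
hypothesis testing relative entropy. In \cite{AJW18}, $\sigma$ ranges over products
$\Phi_{RB}\otimes\sigma_C$. In \cite{ABJNT23}, it ranges over a class of Markov extensions of
$\Phi_{RB}$. Each bound is at least the cost of a protocol. By item 1 of
Theorem~\ref{thm:main}, each is therefore at least $\frac12\Ih$, where $\eps$ is the error of
that protocol. The same is true of the bounds in \cite{DHO16,BCT16}, and of any other one-way
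achievability bound. Item 2 shows that the lower limit $\frac12\Ih$ is reached, up to the
slack $\delta$ and an additive $2\log\frac1\delta+3$. Unlike the near-optimal expression of
\cite{ADJ17}, our quantity involves no auxiliary register and does not depend on the
dimension of $R$.

\subsection{Bounds by conditional mutual information}

A one-shot bound of order $(\cmi+1)/\eps^2$, together with the resulting direct sum theorem,
was stated in \cite{Tou14,Tou15}, and it is quoted in \cite{AJW18}. The later paper
\cite[Section 5]{ABJNT23}, however, presents such a bound as an open question and names the
direct sum theorem as a consequence it would have. The proof of Theorem~\ref{thm:cmi} does
not use the earlier argument.

We note that the bound $\frac12(\mathrm H^\eps_{\max}(C|B)-\mathrm H^\eps_{\min}(C|RB))$ of
\cite{BCT16} is not itself controlled by $\cmi$. Let $R$ and $B$ be trivial, and let $\Phi_C$
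have one eigenvalue $\frac12$ and $n$ eigenvalues $\frac1{2n}$. For small fixed $\eps$, that
bound is $\frac12\log n-O(1)$, whereas $\cmi=0$.

\subsection{Strong converse exponents}

Exponential strong converse bounds for state redistribution were proved in \cite{LWD16}.
Exact exponents are known for related tasks, such as catalytic decoupling \cite{LY24} and the
entanglement cost of state merging \cite{BCRT26}. To our knowledge, Theorem~\ref{thm:exponent}
is the first exact exponent for the communication cost with quantum side information at both
ends.

\section{Conclusion}

We have characterized the one-shot communication cost of quantum state redistribution by a
semidefinite program, for all states and all errors. The characterization gives the strong
converse exponent, and it gives a one-shot bound in terms of the conditional mutual
information whose order is optimal.

Three questions remain. First, Theorem~\ref{thm:cmi} places the best coefficient of $\cmi$ in
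\eqref{eq:substate} between $\frac1{2\gamma}$ and $\frac1\gamma$, and we have not closed this
factor of two. Second, Theorem~\ref{thm:main} with $\delta=1/n$ reduces the second-order
asymptotics of the task to those of the semidefinite program, which we have not evaluated.
Third, our protocols use large embezzling states, and we have made no attempt to bound the
entanglement that optimal communication requires.

\end{document}
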